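\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lem}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[proposition]{Example}
\newtheorem{rem}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Generic points and commensurability of expanding circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be real analytic expanding maps of the circle and let $\mu$ be an ergodic $g$-invariant measure of positive entropy. We show that $\mu$-almost every point is generic for the absolutely continuous invariant measure of $f$, unless some iterates of $f$ and $g$ have a common finite analytic cover. In particular, the theorems of Host and of Rudolph and Johnson hold for all such maps whose degrees are multiplicatively independent.
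\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/\Z$ and let $f:\T\to\T$ be an {\bf expanding map}, by which we mean a real analytic map with $|f'|>1$. It preserves a unique absolutely continuous probability measure $\nu_f$, which is ergodic and has positive density and positive entropy \cite{KS}. A point $x$ is {\bf $f$-generic} if the measures $\frac1N\sum_{n<N}\delta_{f^nx}$ converge weakly to $\nu_f$. For $T_p(x)=px$ this is normality in base $p$.

Let $p,q\ge2$ be multiplicatively independent integers. Cassels \cite{Cas} and Schmidt \cite{Sch} found numbers which are normal in base $p$ but not in base $q$. Rudolph \cite{Rud} and Johnson \cite{Joh} proved that a measure invariant under $T_p$ and $T_q$, whose ergodic components have positive entropy, is the Lebesgue measure. Host \cite{Host} obtained a pointwise form for coprime $p$ and $q$: if $\mu$ is ergodic for $T_q$ with positive entropy, then $\mu$-almost every point is $T_p$-generic. Lindenstrauss \cite{Lin} weakened the coprimality. Hochman and Shmerkin \cite{HS} removed it, and also allowed Pisot bases and a $C^2$ change of coordinates. See also \cite{Ho12,Ho22}.

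To our knowledge, it has remained open whether these theorems hold for non-linear maps. The measure $\mu$ may be replaced by a Gibbs or self-conformal measure of a non-linear system \cite{HS,ARW,BKPW}, but in these works the orbit is still taken under a linear map. Hochman and Shmerkin explain in their introduction that their proof relies on this linearity, and that one of its main steps is likely to fail for most non-linear maps. The results on the Gauss map in \cite{EFS,SW} come from homogeneous dynamics, which is not available for a general expanding map. Hochman's recent theorem on dense orbits in zero entropy \cite{Ho26} depends on commutativity.

In this article we solve the problem for all pairs of analytic expanding maps. We say that $f$ and $g$ are {\bf commensurable} if there are integers $k,l\ge1$, analytic covering maps $\pi_1,\pi_2:\T\to\T$ and a continuous map $e:\T\to\T$ such that
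\begin{equation}\label{comm}
\pi_1\circ e=f^k\circ\pi_1,\qquad \pi_2\circ e=g^l\circ\pi_2 .
\end{equation}
This forces $|\deg f|^k=|\deg g|^l$. Our main result (Theorem~\ref{main}) is that, {\it if $f$ and $g$ are not commensurable and $\mu$ is an ergodic $g$-invariant measure of positive entropy, then $\mu$-almost every point is $f$-generic.} The conclusion is stable under local $C^2$ changes of coordinates, and in this form it is equivalent to non-commensurability. It follows that the singular part of a common invariant measure has zero entropy (Corollary~\ref{rigid}). The result is false for $C^\infty$ maps (Remark~\ref{smooth}).

Our setup resembles the method of Akiyama, Kaneko and Kim \cite{AKK}, which we adapt to commensurable maps in Proposition~\ref{equiv}. To compare two maps, they choose times at which the slopes agree and write one orbit as the image of the other under certain transition maps. They conclude with the Pyatetskii-Shapiro criterion, which asks only for an upper bound on the distribution of the orbit. Their Pisot hypothesis makes the set of transition maps finite. For non-linear maps a similar time change produces a compact family, which is in general infinite. We show that a singular limit measure can occur only if the derivatives of the transition maps carry no entropy of their own, and that this forces commensurability.

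Several other ideas are borrowed. The martingale argument in Proposition~\ref{process} follows \cite{HS,Ho22}. The growth of entropy comes from Hochman's inverse theorem \cite{Ho14}. We find a convolution by comparing two nearby points, as in the projection theorems of Orponen \cite{Orp} and Wu \cite{Wu} and, more distantly, in the drift argument of Benoist and Quint \cite{BQ}. The affine structures attached to inverse branches go back to Sullivan \cite{Sul}, and their separation is a form of the transversality in \cite{RS,GS}.

Section 2 gives the criteria that we use, and Section 3 constructs the transition maps. We prove the main theorem in Section 4 and give examples in Section 5.

\section{Criteria for generic points}

A {\it limit measure} of an orbit is a weak accumulation point of its empirical measures. Limit measures are invariant, so the uniqueness of $\nu_f$ gives the following form of the Pyatetskii-Shapiro criterion (cf.\ \cite[Theorem 2.1]{AKK}).

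\begin{lem}\label{PS}
A point is $f$-generic if and only if every limit measure of its $f$-orbit is absolutely continuous.
\end{lem}

The next statement is the analogue of the main theorem of \cite{AKK}.

\begin{proposition}\label{equiv}
Assume \eqref{comm} and let $v\in\T$. Then $\pi_1(v)$ is $f$-generic if and only if $\pi_2(v)$ is $g$-generic. Moreover, $f$ and $f^k$ have the same generic points.
\end{proposition}

\begin{proof}
The limit measures of an $f$-orbit are the measures $\frac1k\sum_{j<k}f^j_*\rho$, where $\rho$ is a limit measure of the $f^k$-orbit of the same point. The limit measures of the $f^k$-orbit of $\pi_1(v)$ are the images under $\pi_1$ of those of the $e$-orbit of $v$. As $f$ and $\pi_1$ are local diffeomorphisms, in both cases the new measure is absolutely continuous exactly when the old one is. The same holds for $g$ and $\pi_2$, and Lemma~\ref{PS} applies.
\end{proof}

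Logarithms and entropies are in base $2$. We write $H(\cdot\mid\cdot)$ for conditional entropy, $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information, and $[X]_t=\lfloor2^tX\rfloor$, coordinatewise if $X$ is a vector. For a probability measure $\alpha$ on $\R$, let $H_t(\alpha)$ be the entropy of $[X]_t$ when $X$ has law $\alpha$. We quote the inverse theorem, averaged over the components at each level.

\begin{theorem}[{\cite[Theorem 2.7]{Ho14}}]\label{inverse}
For every $\eps>0$ and integer $L\ge1$ there is $\delta>0$ such that the following holds for all large $M$. If probability measures $\alpha,\beta$ on $[0,1]$ satisfy $H_M(\alpha*\beta)<H_M(\alpha)+\delta M$, then there are $\mathcal I,\mathcal J\subset\{1,\dots,M\}$ with $|\mathcal I\cup\mathcal J|>(1-\eps)M$ and
\begin{align*}
H_{l+L}(\alpha)-H_l(\alpha)&\ge(1-2\eps)L\qquad(l\in\mathcal I),\\
H_{l+L}(\beta)-H_l(\beta)&\le2\eps L\qquad(l\in\mathcal J).
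\end{align*}
\end{theorem}

We need a version for random variables which are only nearly independent.

\begin{proposition}\label{growth}
For a sequence of integers $N\to\infty$, let $Y,V$ be uniformly bounded real random variables and $W$ a random variable with finitely many values, all depending on $N$. Assume the following.
\begin{enumerate}
\item Both $H([Y]_N\mid W)$ and $H([Y+V]_N\mid W)$ are at most
\[H([Y]_N\mid[V]_N,W)+o(N).\]
\item For every $\eps>0$ there is $L$ such that, for all large $N$, there are sets $U_1,\dots,U_N\subset\R$ depending on $W$ with $\sum_{t=1}^N\PP(Y\notin U_t)\le\eps N$. Here $U_t$ is a union of dyadic intervals of length $2^{-t-L}$ and fills at most $1/16$ of each dyadic interval of length $2^{-t}$.
\end{enumerate}
Then $H([V]_N\mid W)=o(N)$.
\end{proposition}

\begin{proof}
Fix $\eps$ and take $L$ from (2). Put $\eps_1=\min\{\eps,1/(4L)\}$, take $\delta$ from Theorem~\ref{inverse} for $(\eps_1,L)$, and fix a large $M$. We may assume that $M$ divides $N$. Below, $t$ runs over $0,M,\dots,N-M$. Put $C_t=(W,[Y]_t,[V]_t)$, and let $\alpha_t,\beta_t$ be the conditional laws of the fractional parts of $2^tY$ and $2^tV$ given $C_t$. Set
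\[
\Sigma_1=\sum_t\E H_M(\alpha_t),\quad \Sigma_2=\sum_t\E H_M(\beta_t),\quad
\Sigma_3=\sum_tI([Y]_{t+M};[V]_{t+M}\mid C_t).
\]
The chain rule gives $\Sigma_1\le H([Y]_N\mid W)$, $\Sigma_2\le H([V]_N\mid W)$ and
\[
\Sigma_1+\Sigma_2-\Sigma_3=H([Y]_N,[V]_N\mid W)+O(1).
\]
By (1), the right side is $H([Y]_N\mid W)+H([V]_N\mid W)+o(N)$. Hence both inequalities are equalities up to $o(N)$, and $\Sigma_3=o(N)$.

By Pinsker's inequality, the conditional law of the next $M$ binary digits of $Y$ and $V$ given $C_t$ is, on average, within $o(1)$ of the product of its marginals in total variation. Since $M$ is fixed, replacing it by this product changes the entropy of $[Y]_{t+M}+[V]_{t+M}$ by $o(1)$ on average. A carry changes an entropy by at most $1$, and $[Y+V]_t$ takes at most two values given $C_t$. Therefore
\[
H([Y+V]_N\mid W)\ge\sum_t\bigl(\E H_M(\alpha_t*\beta_t)-3\bigr)-o(N).
\]
By (1), the left side is at most $\Sigma_1+o(N)$. Thus $H_M(\alpha_t*\beta_t)-H_M(\alpha_t)$ has mean at most $3+o(1)$ when $t$ is chosen uniformly. It is always at least $-1$. So it is less than $\delta M$ outside an event of probability $5/(\delta M)$, and then Theorem~\ref{inverse} provides $\mathcal I$ and $\mathcal J$.

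If $\PP(Y\in U_{t+l}\mid C_t)\ge1/2$, then $H_{l+L}(\alpha_t)-H_l(\alpha_t)\le1+L-4/2=L-1$, and so $l\notin\mathcal I$. Hence $|\mathcal I|\le2\sum_{l=1}^M\PP(Y\notin U_{t+l}\mid C_t)$, and this bound has mean at most $2\eps M$. Moreover,
\[
H_M(\beta_t)\le L+\frac1L\sum_{l=1}^M\bigl(H_{l+L}(\beta_t)-H_l(\beta_t)\bigr)\le L+3\eps_1M+|\mathcal I|.
\]
We obtain $\Sigma_2/N\le L/M+5\eps+5/(\delta M)$ for large $N$. Let $M\to\infty$ and then $\eps\to0$.
\end{proof}

\section{Transition maps}

From here until Lemma~\ref{final}, the expanding maps $f$ and $g$ preserve orientation and fix $0$. Let $p,q\ge2$ be their degrees and $F,G:\R\to\R$ their lifts fixing $0$. We introduce some objects for $g$. Those for $f$ are defined in the same way, and a superscript distinguishes them when necessary.

Write $\cN u=u''/u'$, so that $\cN(u\circ v)=(\cN u\circ v)v'+\cN v$. On a thin strip around $\R$, the map $G^{-1}$ is holomorphic and $0<|(G^{-1})'|\le\lambda^{-1}$ for some $\lambda>1$. It maps the strip into itself, and
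\[
\cN(G^{-m})=\sum_{l=0}^{m-1}\bigl((\cN G^{-1})\circ G^{-l}\bigr)(G^{-l})'.
\]
The $l$-th term is $O(\lambda^{-l})$ and has period $q^{l+1}$. By Cauchy's estimate we get, on $\R$,
\begin{equation}\label{dist}
|(G^{-m})^{(K)}|\le C_K\,(G^{-m})'\qquad(K\ge2,\ m\ge0).
\end{equation}
In particular $\log(G^{-m})'$ is Lipschitz, uniformly in $m$. This implies the usual bounded distortion property: if $|Q|\,(G^m)'(x)=O(1)$ at one point $x$ of an interval $Q$, then $(G^m)'$ varies by a bounded factor on $Q$. Indeed, this is immediate when the bound is small, and in general we first discard a bounded number of iterates.

Let $\Z_q$ be the ring of $q$-adic integers. For $b\in\Z_q$, choose integers $b_m\equiv b\pmod{q^m}$ and put
\[
N_b(z)=\lim_{m\to\infty}\cN(G^{-m})(z+b_m),\qquad
\psi_b(z)=\lim_{m\to\infty}\frac{G^{-m}(z+b_m)-G^{-m}(b_m)}{(G^{-m})'(b_m)}.
\]
Then $N_b$ is analytic and depends continuously on $b$. It is a uniform limit of periodic functions, and each of its derivatives is bounded independently of $b$. We have $\cN\psi_b=N_b$ and
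\begin{equation}\label{funct}
N_b(z+1)=N_{b+1}(z),\qquad N_{qb}(Gz)\,G'(z)+\cN G(z)=N_b(z).
\end{equation}
Writing $G^{-m}=G^{-(m-l)}\circ G^{-l}$ and using \eqref{dist}, we find $|\psi_b(\pm q^l)|\ge\lambda^l/C$. Hence $\psi_b$ is an analytic diffeomorphism of $\R$.

There is a unique increasing homeomorphism $h_g$ of $\R$ with $h_g(x+1)=h_g(x)+1$ and $G(h_g(x))=h_g(qx)$, see \cite{Shu}. We call $g$ {\bf linearizable} if $h_g$ is an analytic diffeomorphism. The following lemma is proved in the appendix.

\begin{lem}\label{sep}
If $g$ is linearizable, then $N_b$ does not depend on $b$. Otherwise the functions $N_b$, $b\in\Z_q$, are pairwise distinct, and $\int\log g'\,d\rho$ is not the same for all $g$-invariant probability measures $\rho$.
\end{lem}

An increasing diffeomorphism $\gamma$ of $\R$ is {\it admissible}, with the pair $(a,b)\in\Z_p\times\Z_q$, if $\psi^f_a\circ\gamma\circ(\psi^g_b)^{-1}$ is affine. Equivalently,
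\begin{equation}\label{ode}
\cN\gamma=N^g_b-(N^f_a\circ\gamma)\,\gamma'.
\end{equation}
Admissible maps are analytic. By \eqref{funct}, if $\gamma$ is admissible, then so are $\gamma\pm1$, $\gamma(\cdot\pm1)$, $F\circ\gamma$ and $\gamma\circ G^{-1}$.

Put $G_i(z)=G^{-1}(z+i)$ for $0\le i<q$. A sequence of digits $(i_m)_{m\in\Z}$ defines points $z_m\in[0,1]$ by $z_{m-1}=G_{i_m}(z_m)$. Let $\mu$ be an ergodic $g$-invariant probability measure of entropy $\eta>0$. It has no atoms, and so it corresponds to a stationary ergodic digit process of entropy $\eta$ for which $z_0$ has law $\mu$. For a constant $C$, let $\cK$ be the set of $\gamma\in C^1[0,1]$ such that $\gamma(0)\in[0,1]$, $C^{-1}\le\gamma'\le C$ and $\log\gamma'$ is $C$-Lipschitz. It is compact in the $C^1$ topology.

\begin{proposition}\label{process}
Let $\phi:[0,1]\to\R$ be $C^2$ with $\phi'>0$. Suppose that $\phi(x)\bmod1$ fails to be $f$-generic for a set of $x$ of positive $\mu$-measure. Then, for some $C$, there is a stationary process $(\xi_m,\gamma_m)_{m\in\Z}$, where $\gamma_m\in\cK$ and $\xi_m=(i_m,\kappa_m,j_m)$ ranges over a finite set of integer triples with $\kappa_m\ge0$, which has the following properties.
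\begin{enumerate}
\item $\gamma_m=F^{\kappa_m}\circ\gamma_{m-1}\circ G_{i_m}-j_m$.
\item The process $(i_m)$ is the digit process of $\mu$. If $\cP_m$ is the $\sigma$-algebra generated by $(\xi_l,\gamma_l)_{l\le m}$, then the conditional law of $i_1$ given $\cP_0$ equals its conditional law given $(i_l)_{l\le0}$.
\item With $y_m=\gamma_m(z_m)$, the law of $y_0$ is singular.
\end{enumerate}
\end{proposition}

\begin{proof}
We first make the time change. Take the digit process of $\mu$ and put $x=z_0$ and $u_m=\phi\circ G_{i_1}\circ\dots\circ G_{i_m}$ for $m\ge0$. Let $k(m)$ be the least $k\ge0$ for which $F^ku_m[0,1]$ has length at least $\phi(1)-\phi(0)$. Let $\gamma_m$ be the integer translate of $F^{k(m)}\circ u_m$ with $\gamma_m(0)\in[0,1)$. The length of $\gamma_m[0,1]$ is bounded above and below, and \eqref{dist} gives
\[
|\log\gamma_m'(z)-\log\gamma_m'(\tilde z)|\le C|\gamma_m(z)-\gamma_m(\tilde z)|+C|z-\tilde z|.
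\]
Hence $\gamma_m\in\cK$ for a suitable constant. Relation (1) holds for $m\ge1$ with $\kappa_m=k(m)-k(m-1)\ge0$, and $\kappa_m,j_m$ are bounded. Also $\liminf k(m)/m>0$ and
\begin{equation}\label{time}
f^{k(m)}(\phi(x))=\gamma_m(z_m)\bmod1 .
\end{equation}
Give the remaining undefined coordinates fixed values. We obtain a random point $\omega=(\xi_m,\gamma_m)_{m\in\Z}$ of a compact sequence space with shift $S$. Its coordinates up to time $m$ depend only on the digits up to time $m$.

For a digit $d$, let $P_d$ be the conditional probability of $i_1=d$ given $(i_l)_{l\le0}$, and $P_{d,n}$ that given $(i_l)_{-n<l\le0}$. Let $\varphi$ be a continuous function of finitely many coordinates of index at most $0$. The variables $\bigl(\varphi\cdot(1_{i_1=d}-P_d)\bigr)(S^m\omega)$ are bounded martingale differences, so their averages tend to $0$ almost surely. By the ergodic theorem, almost surely the digit sequence is generic for its law and the averages of $|P_d-P_{d,n}|(S^m\omega)$ tend to $\|P_d-P_{d,n}\|_1$. Fix a realization for which $\phi(x)$ is not $f$-generic and for which these statements hold for all $d$, all $n$ and a countable dense set of $\varphi$.

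By Lemma~\ref{PS}, along some sequence $N_j$ the empirical measures of the orbit of $\phi(x)$ converge to a measure $\nu$ which is not absolutely continuous. Choose $M_j$ with $k(M_j)\le N_j<k(M_j+1)$. Passing to a subsequence, $M_j^{-1}\sum_{m<M_j}\delta_{S^m\omega}$ converges to a shift invariant law. It satisfies (1), and its digits have the required law. Under this law,
\[
|\E[\varphi\cdot(1_{i_1=d}-P_{d,n})]|\le\|\varphi\|_\infty\|P_d-P_{d,n}\|_1 .
\]
Letting $n\to\infty$ gives (2). By \eqref{time}, $\nu$ is proportional to $\E\sum_{0\le l<\kappa_1}\delta_{f^ly_0}$. So there is a Lebesgue null set $Z\subset\T$ which contains $y_0\bmod1$ with positive probability. Replacing $Z$ by $\bigcup_{l,l'\ge0}f^{-l}f^{l'}Z$, we make this event shift invariant. Condition on it, so that (3) holds. An invariant event belongs to $\cP_0$ up to a null set, and the digit process is ergodic. Hence (1) and (2) are preserved.
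\end{proof}

We fix this process until Lemma~\ref{final}. Iterating (1), we get for $m\ge0$
\begin{equation}\label{iter}
\Phi_m\circ\gamma_m=\gamma_0\circ\Psi_m,\qquad
\Phi_m(y)=F^{-k_m}(y+A_m),\quad\Psi_m(z)=G^{-m}(z+B_m).
\end{equation}
Here $k_m=\kappa_1+\dots+\kappa_m$, $B_m=i_m+qi_{m-1}+\dots+q^{m-1}i_1$, and $A_m=p^{\kappa_m}A_{m-1}+j_m$ with $A_0=0$. Put
\[
\Theta_m=(B_m,k_m,A_m),\qquad\delta_m=\Psi_m(1)-\Psi_m(0).
\]
We have $z_0=\Psi_m(z_m)$ and $y_0=\Phi_m(y_m)$. By \eqref{dist} and \eqref{iter},
\begin{equation}\label{size}
\Phi_m'\asymp\Psi_m'\asymp\delta_m\quad\text{on bounded intervals},
\end{equation}
where $\asymp$ means equality up to a bounded factor. Almost surely $\delta_m=2^{-m\chi+o(m)}$ with $\chi=\int\log g'\,d\mu$.

By (2), the conditional law of $(i_m)_{m\ge1}$ given $\cP_0$ depends only on the past digits. Hence
\begin{equation}\label{digits}
H(B_n\mid\cP_0)=n\eta,\qquad H(B_n)=n\eta+o(n).
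\end{equation}
The conditional probability of the observed value of $B_n$ is almost surely $2^{-n\eta+o(n)}$. Therefore the conditional law of $z_0$ given $\cP_0$ has no atoms.

Now apply \eqref{iter} between the times $-m$ and $0$. As $m\to\infty$, the integers $A_m\circ S^{-m}$ and $B_m\circ S^{-m}$ converge to random elements $a\in\Z_p$ and $b\in\Z_q$. Take logarithms of derivatives in \eqref{iter} and subtract the values at $z=0$. The term coming from $\gamma_{-m}$ is $O(\lambda^{-m})$, and in the limit we obtain the integrated form of \eqref{ode} on $[0,1]$. Thus {\it $\gamma_0$ extends to an admissible map with the pair $(a,b)$.} We use this extension from now on, and \eqref{iter} holds on $\R$ by analytic continuation. By \eqref{ode}, the vectors
\[
J^K_m=\bigl(\gamma_m'(z_m),\dots,\gamma_m^{(K)}(z_m)\bigr)
\]
are bounded for each $K$. We write $s_m=\gamma_m'(z_m)$ and $w_m=(z_m,y_m)$.

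\section{Commensurability condition}

Put $X^{(n)}=[X]_{n\chi}$. For random variables depending on $n$, write $U\prec V$ if $H(U\mid V)=o(n)$. This relation is transitive. We often use the following fact. If $X$ is bounded and differs from a function of $V$ by at most $2^{-n\chi+o(n)}$ in probability, then $X^{(n)}\prec V$. Let $T=\Theta_n\circ S^n$.

\begin{lem}\label{indep}
We have $\Theta_n\prec w_0^{(n)}\prec\Theta_n$. There is $D\ge0$ such that, for every $K$,
\[
H(\Theta_n)=Dn+o(n),\qquad H\bigl(T\mid\Theta_n,(J_0^K)^{(n)}\bigr)=Dn+o(n).
\]
\end{lem}

\begin{proof}
By \eqref{size}, $\Theta_n$ determines $w_0$ up to $O(\delta_n)$. Conversely, $k_n$ takes $O(n)$ values. Given $k_n$, the intervals $\Phi_n[0,C+1]$ have bounded overlap as $A_n$ varies, and so do the intervals $\Psi_n[0,1]$ as $B_n$ varies. The correct ones contain $y_0$ and $z_0$, and have length $\asymp\delta_n$. On the event $\delta_n\ge2^{-n\chi-\eps n}$, whose probability tends to $1$, this leaves $O(n2^{2\eps n})$ choices for $\Theta_n$ given $w_0^{(n)}$. Since $\Theta_n$ has $2^{O(n)}$ possible values, the first assertion follows.

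As $\Theta_{m+n}$ is a function of $\Theta_m$ and $\Theta_n\circ S^m$, the sequence $H(\Theta_n)$ is subadditive. This defines $D$. Drop the superscript $K$, and let $\beta_n$ be the conditional entropy in the statement. Clearly $\beta_n\le Dn+o(n)$.

Differentiate \eqref{iter} up to $K$ times at $z_m$ and divide by $\delta_m$. By \eqref{dist} and \eqref{size}, the derivatives of $\Phi_m/\delta_m$ and $\Psi_m/\delta_m$ of each positive order are bounded, and $\Phi_m'/\delta_m$ is bounded below. Solving for $\gamma_m'(z_m),\gamma_m''(z_m),\dots$ in turn, we find that, given $\Theta_m$, the vector $J_m$ is a Lipschitz function of $(J_0,w_m)$, with a constant independent of $m$. Put $T_l=\Theta_n\circ S^{ln}$. Since $w_{(l-1)n}^{(n)}\prec T_{l-1}$, it follows that for each fixed $l\ge1$
\[
J_{(l-1)n}^{(n)}\prec(J_0^{(n)},T_0,\dots,T_{l-1}).
\]
By stationarity, $H(T_l\mid J_0^{(n)},T_0,\dots,T_{l-1})\le\beta_n+o(n)$. Summing over $1\le l<L$ gives
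\[
LDn+o(n)=H(\Theta_{Ln})\le C'n+(L-1)\beta_n+o(n),
\]
where $C'$ does not depend on $L$. As $L$ is arbitrary, $\beta_n\ge Dn-o(n)$.
\end{proof}

The next lemma is the only place where we use the singularity of $y_0$.

\begin{lem}\label{jets}
For every $K\ge1$ we have $(J_0^K)^{(n)}\prec\Theta_n$.
\end{lem}

\begin{proof}
Take two copies of the process which agree up to time $n$ and are conditionally independent given $\cP_n$. We mark the second copy with a tilde. Then $\tilde\gamma_0=\gamma_0$ and $\tilde\Theta_n=\Theta_n$. Put $\Delta=\tilde z_0-z_0$, so that $|\Delta|\asymp\delta_n|\tilde z_n-z_n|$. The law of the last factor does not depend on $n$ and has no atom at $0$. Hence $|\Delta|=2^{-n\chi+o(n)}$ in probability. Taylor's formula gives
\begin{equation}\label{taylor}
\tilde y_0=y_0+s_0\Delta+O(\Delta^2).
\end{equation}
Let $B$ and $\tilde B$ be the first coordinates of $T$ and $\tilde T$. They record the digits from time $n+1$ to $2n$. Given $\cP_n$, the variable $\tilde B$ is independent of the first copy. By \eqref{digits}, its mutual information with the whole first copy is therefore $o(n)$. Lemma~\ref{indep} gives $I((J_0^K)^{(n)};T\mid\Theta_n)=o(n)$. Consequently, it is enough to prove
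\begin{equation}\label{enough}
(J_0^K)^{(n)}\prec(\Theta_n,T,\tilde B).
\end{equation}

First let $K=1$. Put $W=(\Theta_n,B,\tilde B)$ and $\Delta_*=\tilde\Psi_{2n}(0)-\Psi_{2n}(0)$, which is a function of $W$. Define bounded random variables by
\[
Y=\frac{y_0-\Phi_n(0)}{\delta_n},\qquad
\tilde Y=\frac{\tilde y_0-\Phi_n(0)}{\delta_n},\qquad
V=\frac{s_0\Delta_*}{\delta_n}.
\]
We check the assumptions of Proposition~\ref{growth} with $N=\lfloor n\chi\rfloor$.

Since $|\Delta-\Delta_*|\le\delta_{2n}+\tilde\delta_{2n}$, \eqref{taylor} gives $|\tilde Y-Y-V|\le2^{-n\chi+o(n)}$ in probability. Given $\Theta_n$, the variable $Y$ is a bi-Lipschitz function of $y_n$. Thus $Y^{(n)}\prec(\Theta_n,T)$, and
\[
H(Y^{(n)}\mid W)\le H(T\mid B)+o(n)=(D-\eta)n+o(n).
\]
The same bound holds for $\tilde Y$, and hence for $Y+V$. In the other direction, $T\prec(\Theta_n,B,Y^{(n)})$ and $V^{(n)}\prec(W,s_0^{(n)})$. By Lemma~\ref{indep} and the near independence of $\tilde B$,
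\begin{align*}
H(Y^{(n)}\mid V^{(n)},W)&\ge H(Y^{(n)}\mid s_0^{(n)},W)-o(n)\\
&\ge H(T\mid\Theta_n,s_0^{(n)},\tilde B)-H(B)-o(n)=(D-\eta)n-o(n).
\end{align*}
This proves the first assumption.

Let $\eps'>0$. As $y_0$ is singular, there is a finite union $Z$ of arcs of $\T$ with total length less than $\eps'$ and $\PP(y_0\bmod1\notin Z)<\eps'$. For a large constant $C_0$ and $r>0$, put
\[
U(r)=\{y\in\R: C_0^{-1}\le r\,(F^k)'(y)\le C_0\text{ and }F^k(y)\bmod1\in Z\text{ for some }k\ge0\}.
\]
Let $Q$ be an interval of length $r$. By bounded distortion, only $O(1)$ values of $k$ contribute to $U(r)\cap Q$, and for each of them $(F^k)'\asymp1/r$ on $Q$. So $U(r)\cap Q$ is covered by intervals of total length $O(\eps'r)$, whose number is bounded in terms of $Z$. Let $U_t$ be the union of the dyadic intervals of length $2^{-t-L}$ which meet
\[
\delta_n^{-1}\bigl(U(\delta_n2^{-t})-\Phi_n(0)\bigr).
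\]
If $\eps'$ is small and $L$ is large, $U_t$ fills at most $1/16$ of each dyadic interval of length $2^{-t}$.

Suppose $r=\delta_n2^{-t}\ge\delta_{2n}$, and let $m\in[n,2n]$ be least with $\delta_m\le r$. Then $\delta_m\asymp r$, so each $m$ arises from $O(1)$ values of $t$. By \eqref{size}, $r\,(F^{k_m})'(y_0)\asymp1$; we take $C_0$ to be the implied constant. Thus $y_m\bmod1\in Z$ implies $Y\in U_t$. The expected number of $t\le N$ with $r<\delta_{2n}$ is $o(n)$. Hence $\sum_t\PP(Y\notin U_t)\le O(\eps'n)+o(n)$, which proves the second assumption.

Proposition~\ref{growth} now gives $V^{(n)}\prec W$. Since $|\Delta_*|/\delta_n=2^{o(n)}$ in probability, we get $s_0^{(n)}\prec W$. This is \eqref{enough} for $K=1$.

Assume the lemma for some $K\ge1$, and put $W'=(\Theta_n,T,\tilde B)$. Since $W'$ determines $\Theta_{2n}$, we have $w_0^{(2n)}\prec W'$ and $(J_0^K)^{(2n)}\prec W'$. Also $\tilde z_0^{(2n)}\prec W'$, and then \eqref{taylor} gives $\tilde y_0^{(2n)}\prec W'$. Applying Lemma~\ref{indep} and the induction hypothesis to the second copy, we obtain $\tilde\Theta_{2n}\prec W'$ and $(\tilde J_0^K)^{(2n)}\prec W'$. Finally,
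\[
\gamma_0^{(K+1)}(z_0)=\frac{\gamma_0^{(K)}(\tilde z_0)-\gamma_0^{(K)}(z_0)}{\Delta}+O(\Delta),
\]
which yields \eqref{enough} for $K+1$.
\end{proof}

Write $\xi_{>m}=(\xi_l)_{l>m}$, and let $\cF_m$ be the $\sigma$-algebra generated by $\xi_{>m}$ and $s_m$. The point $w_m$ is a function of $\xi_{>m}$, and so is
\[
s_{m+1}/s_m=(F^{\kappa_{m+1}})'(y_m)/G'(z_m).
\]
Therefore $\cF_{m-1}$ is generated by $\cF_m$ and $\xi_m$.

\begin{lem}\label{meas}
The map $\gamma_0$ is $\cF_0$-measurable, up to a null set.
\end{lem}

\begin{proof}
By analyticity it suffices to treat each $J_0^K$. The case $K=1$ is trivial. Let $K\ge2$, assume the case $K-1$, and put $X_m=\gamma_m^{(K)}(z_m)/s_m$. By Proposition~\ref{process}(1),
\[
X_{m+1}=G'(z_m)^{1-K}X_m+(\text{an $\cF_m$-measurable term}).
\]
Hence $X_0=c_mX_{-m}+e_m$ for $m\ge0$, where $c_m,e_m$ are $\cF_{-m}$-measurable, $c_0=1$ and $c_{m+1}/c_m$ lies in a fixed compact subset of $(0,\lambda^{-1}]$. Let $R_m$ be the conditional law of $X_m$ given $\cF_m$. As $\Theta_n$ is $\cF_0$-measurable, Lemma~\ref{jets} gives $\E H_t(R_0)=o(t)$.

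We use entropy averaged over translations, as in \cite{Var}. If $X$ has law $R$, put
\[
\mathsf h(R,r)=\int_0^1H\bigl(\lfloor2X/r+2\theta\rfloor\bigm|\lfloor X/r+\theta\rfloor\bigr)\,d\theta .
\]
This is non-negative and concave in $R$. It is unchanged when $(X,r)$ is replaced by $(cX+e,cr)$ with $c>0$. It is positive if $R$ is not a point mass and its support has diameter less than $r/2$. Fix $\ell$ such that $|X_0|<\ell/(4\lambda)$. Writing $\mathsf h$ as a difference of averaged entropies at the scales $r/2$ and $r$, we obtain by telescoping
\begin{equation}\label{tele}
\int_{2^{-t}}^{\ell}\E\,\mathsf h(R_0,r)\,\frac{dr}r\le\E H_t(R_0)+O(1)=o(t).
\end{equation}
For fixed $r$, the events $\{r/c_m\in[\ell/\lambda,\ell)\}\in\cF_{-m}$ are disjoint. Concavity gives
\[
\E\,\mathsf h(R_0,r)\ge\sum_{m\ge0}\E\bigl[1_{r/c_m\in[\ell/\lambda,\ell)}\,\mathsf h(R_{-m},r/c_m)\bigr].
\]
Integrate over $r$ as in \eqref{tele}. There is $c>0$ such that, for large $t$, each $m\le ct$ contributes exactly $\int_{\ell/\lambda}^{\ell}\E\,\mathsf h(R_0,r)\,dr/r$. This number must vanish by \eqref{tele}. So $R_0$ is almost surely a point mass.
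\end{proof}

\begin{lem}\label{past}
Neither $a$ nor $b$ is $\cF_0$-measurable, even up to a null set.
\end{lem}

\begin{proof}
Put $\Xi_n=(\xi_{-n+1},\dots,\xi_0)$ and $\eta'=H(\xi_0\mid\xi_{>0})$, so that $H(\Xi_n)=n\eta'+o(n)$ and $H(\Xi_n\mid\xi_{>0})=n\eta'$. We first show that the slope carries no further information, as for the neutral direction in \cite{LY}. Let $v_m=c\log s_m\bmod1$, where $c>0$ is so small that $v_m$ determines $s_m$. Let $\theta$ be uniform on $\T$ and independent of the process, and let $Q_t$ be the dyadic arc of length $2^{-t}$ containing $\theta+v_0$. For $m\le0$, the variable $\theta_m=\theta+v_0-v_m$ is again uniform and independent of the process. Moreover $\theta_m-\theta$ is a function of $\xi_{>m}$, and $\theta_m+v_m=\theta+v_0$. Hence $H(\xi_m\mid\xi_{>m},\theta,Q_t)$ does not depend on $m\le0$, and
\[
nH(\xi_0\mid\xi_{>0},\theta,Q_t)=H(\Xi_n\mid\xi_{>0},\theta,Q_t)\ge n\eta'-t .
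\]
Letting $n\to\infty$ and then $t\to\infty$, we get $H(\xi_0\mid\cF_0)=\eta'$. Thus $H(\Xi_n\mid\cF_0)=n\eta'$ and $I(\Xi_n;\cF_0)=o(n)$.

Write $(B,k,A)=\Theta_n\circ S^{-n}$, a function of $\Xi_n$. By \eqref{digits}, $H(B\mid\cF_0)\ge n\eta-o(n)$. Since $b$ determines $B$, it is not $\cF_0$-measurable.

Given $\gamma_{-n}$ and $(k,A)$, the point $z_{-n}$ lies in a known interval of length $\asymp\delta_n\circ S^{-n}$, by \eqref{size}. This leaves $O(1)$ choices for $B$. Hence
\[
H(k,A)\ge H(B\mid\cP_{-n})-O(1)=n\eta-O(1),
\]
and so $H(k,A\mid\cF_0)\ge n\eta-o(n)$. On the other hand, $k=O(n)$, $A\equiv a\pmod{p^k}$ and $A=O(p^k)$. Thus $a$ leaves only $O(n)$ choices for $(k,A)$, and it is not $\cF_0$-measurable.
\end{proof}

\begin{lem}\label{final}
If at least one of $f$ and $g$ is not linearizable, then $f$ and $g$ are commensurable.
\end{lem}

\begin{proof}
Take two copies of the process which are conditionally independent given $\cF_0$. By Lemma~\ref{meas} they have the same $\gamma_0$, which is admissible with two pairs $(a,b)$ and $(\tilde a,\tilde b)$. Subtracting the two equations \eqref{ode} gives
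\begin{equation}\label{forms}
N^g_b-N^g_{\tilde b}=\bigl((N^f_a-N^f_{\tilde a})\circ\gamma_0\bigr)\gamma_0'\quad\text{on }\R .
\end{equation}
By Lemmas~\ref{past} and \ref{sep}, with positive probability one of the two sides is not identically zero, and then neither is. In particular $f$ is not linearizable. On this event $|N^g_b-N^g_{\tilde b}|$ and $|N^f_a-N^f_{\tilde a}|$ are non-zero almost periodic functions, so they have positive mean values. Integrating the absolute value of \eqref{forms} from $0$ to $x$, we see that the event
\[
\mathcal E=\Bigl\{r_0:=\lim_{x\to\pm\infty}\gamma_0(x)/x\text{ exists in }(0,\infty)\Bigr\}
\]
has positive probability.

Put $\Gamma_m=h_f^{-1}\circ\gamma_m\circ h_g$. Then \eqref{iter} becomes
\begin{equation}\label{top}
\Gamma_m(x)=p^{k_m}\,\Gamma_0\bigl((x+B_m)/q^m\bigr)-A_m .
\end{equation}
As $h_f(x)-x$ and $h_g(x)-x$ are bounded, $\mathcal E$ is shift invariant, and on it $\Gamma_m$ has the asymptotic slope $r_m=p^{k_m}q^{-m}r_0$. By the theorems of Egorov and Poincar\'e, almost surely on $\mathcal E$ there is a sequence $m\to\infty$ along which $r_m$ stays in a compact subset of $(0,\infty)$ and $\Gamma_m(x)/x-r_m\to0$ uniformly as $|x|\to\infty$. If $x,\tilde x$ differ from $\lim B_m/q^m$, then along this sequence
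\[
\Gamma_0(x)-\Gamma_0(\tilde x)=p^{-k_m}\bigl(\Gamma_m(q^mx-B_m)-\Gamma_m(q^m\tilde x-B_m)\bigr)=r_0(x-\tilde x)+o(1).
\]
Therefore $\Gamma_m(x)=r_mx+\theta_m$ for some real $\theta_m$, almost surely on $\mathcal E$. It remains to show that $r_0$ and $\theta_0$ are rational.

For $r>0$, let $\cS(r)$ be the set of $\theta\in\R$ for which $\gamma=h_f(r\,h_g^{-1}(\cdot)+\theta)$ is admissible. It is invariant under adding $\pm1$ and $\pm r$. If $p^k=q^l$, it is mapped into itself by $\theta\mapsto p^k\theta$. Such a $\gamma$ sends unit intervals to intervals of length $\asymp1$, and \eqref{ode} then gives $\gamma'\asymp1$ on $\R$, with constants independent of $\theta$. Composing one of these maps with the inverse of another, we get
\begin{equation}\label{bilip}
|h_f(Q+t)|\asymp|h_f(Q)|
\end{equation}
uniformly for all intervals $Q$ and all $t$ in the closure of $\cS(r)-\cS(r)$.

We claim that, for $d=p^k$, every $T_d$-invariant probability measure $\rho$ carried by the closure of $\cS(r)\bmod1$ has finite support. Put $\varphi=\log(F^k)'\circ h_f$. By bounded distortion,
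\[
\sum_{j<n}\varphi(d^jx)=-\log|h_f[x,x+d^{-n}]|+O(1).
\]
By \eqref{bilip}, these sums change by $O(1)$ when $x$ is replaced by $x+t$. Let $\rho'$ be the law of the difference of two independent points with law $\rho$. Integrating in $x$ and $t$, we obtain $\int\varphi\,d(\nu*\rho')=\int\varphi\,d\nu$ for every $T_d$-invariant probability measure $\nu$. Since $\nu*\rho'$ is again invariant, we may replace $\rho'$ by any convolution power. If $\rho$ has infinite support, these powers converge to the Lebesgue measure. Then $\int\varphi\,d\nu$ does not depend on $\nu$, contrary to Lemma~\ref{sep} for $f$. The claim is proved.

If $r$ is irrational and $\cS(r)\neq\emptyset$, then $\cS(r)$ is dense, and the Lebesgue measure contradicts the claim. Hence $r_0$ is rational on $\mathcal E$. Choose $r=n_1/n_2$ with positive integers $n_1,n_2$ and $\PP(\mathcal E\cap\{r_0=r\})>0$, and take a typical point of this event. It has return times $m\ge1$ with $r_m=r$, and for these $p^{k_m}=q^m$. Let $d=p^k=q^l$ be the least common power of $p$ and $q$. At a return time, \eqref{top} gives
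\[
n_2\theta_m\equiv d^{m/l}n_2\theta_0\pmod1 .
\]
Let $\rho$ be a limit measure of the $T_d$-orbit of $\theta_0$. By the claim its support is finite, and so consists of rational points. By the ergodic theorem, for each open arc with rational endpoints containing $n_2\theta_0$, the times $m$ with $r_m=r$ and $n_2\theta_m$ in this arc have positive density. Hence $n_2\theta_0\bmod1$ belongs to the image of the support of $\rho$ under multiplication by $n_2$. So $\theta_0$ is rational.

The $T_d$-orbit of $\theta_0$ is thus eventually periodic. We obtain $\theta\in\cS(r)$ and $n\ge1$ with $(d^n-1)\theta\in\Z$. The corresponding analytic diffeomorphism $\gamma$ satisfies
\[
\gamma(z+n_2)=\gamma(z)+n_1,\qquad F^{kn}\circ\gamma\equiv\gamma\circ G^{ln}\pmod1 .
\]
Then $\pi_1(v)=\gamma(n_2v)$, $\pi_2(v)=n_2v$ and $e(v)=G^{ln}(n_2v)/n_2$ define maps of $\T$ satisfying \eqref{comm} for $f^{kn}$ and $g^{ln}$.
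\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
For real analytic expanding maps $f$ and $g$ of $\T$, the following are equivalent.
\begin{enumerate}
\item The maps $f$ and $g$ are not commensurable.
\item Let $\mu$ be an ergodic $g$-invariant probability measure of positive entropy, $U\subset\T$ an open arc and $\phi:U\to\T$ a $C^2$ map whose derivative does not vanish. Then $\phi(x)$ is $f$-generic for $\mu$-almost every $x\in U$.
\end{enumerate}
In particular, {\rm(2)} holds if $|\deg f|$ and $|\deg g|$ are multiplicatively independent.
\end{theorem}

\begin{proof}
Suppose that \eqref{comm} holds, and let $\phi$ be $\pi_1$ composed with a local inverse of $\pi_2$. By Proposition~\ref{equiv}, $\phi(x)$ is $f$-generic only if $x$ is $g$-generic. Any fully supported Bernoulli measure $\mu\ne\nu_g$ for the coding of $g$ then violates (2).

Conversely, assume (1). We may replace $f$ and $g$ by their squares, by Proposition~\ref{equiv} and because $\mu$ is the average of at most two ergodic $g^2$-invariant measures of positive entropy. Conjugating each map by a rotation, we may assume that both fix $0$. Almost every $x\in U$ lies in an interval $\Psi[0,1]\subset U$ with $\Psi=G_{i_1}\circ\dots\circ G_{i_m}$, and the image under $\Psi^{-1}$ of $\mu$ restricted to this interval is at most $\mu$. So we may replace $\phi$ by a lift of $\phi\circ\Psi$ to $[0,1]$. Conjugating $f$ by $x\mapsto-x$ if necessary, we may assume $\phi'>0$.

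If $f$ and $g$ are both linearizable, then (1) says that $p$ and $q$ are multiplicatively independent. In this case we use \cite[Theorem 1.10]{HS}: the image of an ergodic $T_q$-invariant measure of positive entropy under a $C^2$ diffeomorphism of $\R$ is carried by numbers normal in base $p$. We apply it to $(h_g^{-1})_*\mu$ and an extension of $h_f^{-1}\circ\phi\circ h_g$, and obtain (2).

Otherwise, a failure of (2) would produce the process of Proposition~\ref{process}, and Lemma~\ref{final} would contradict (1).
\end{proof}

\begin{cor}\label{rigid}
Let $f$ and $g$ be non-commensurable expanding maps, and let $\mu$ be a probability measure invariant under both. Then the singular part of $\mu$ has zero entropy for both maps. The absolutely continuous part of $\mu$ vanishes unless $\nu_f=\nu_g$.
\end{cor}

\begin{proof}
Let $\mu^+$ be the part of $\mu$ formed by the $g$-ergodic components of positive entropy. By Theorem~\ref{main}, it is carried by the set of $f$-generic points. By the ergodic theorem for $f$, the restriction of $\mu$ to this set is a multiple of $\nu_f$. Hence $\mu^+$ is absolutely continuous, and the singular part has zero $g$-entropy. The same holds with $f$ and $g$ exchanged. The absolutely continuous part of $\mu$ is invariant under both maps, so it is a multiple of both $\nu_f$ and $\nu_g$.
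\end{proof}

\begin{cor}\label{schw}
If $f$ and $g$ are expanding maps and every $f$-generic point is $g$-generic, then $f$ and $g$ are commensurable.
\end{cor}

\begin{proof}
Otherwise, apply Theorem~\ref{main} to a Bernoulli measure $\mu\ne\nu_g$ of positive entropy.
\end{proof}

\begin{rem}\label{smooth}
Analyticity cannot be replaced by smoothness. Let $u$ be a non-decreasing $C^\infty$ function on $[0,1]$ which equals $0$ on $[0,1/3]$ and $1$ on $[2/3,1]$. Then $f(x)=3x+u(x)\bmod1$ is a $C^\infty$ map of degree $4$ with $f'\ge3$. It agrees with $T_3$ on the middle third Cantor set, so no point of that set is $f$-generic.
\end{rem}

\begin{rem}
We prove nothing about measures of zero entropy. For non-atomic $\mu$, the conclusion of Theorem~\ref{main} for $T_2$ and $T_3$ would imply Furstenberg's conjecture on their common invariant measures. When $f$ and $g$ are commensurable, the theorem does not decide which individual maps $\phi$ satisfy (2).
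\end{rem}

\section{Examples}

\begin{exam}
For $0\le t<1$ put
\[
f_t(x)=2x+\frac t{2\pi}\sin2\pi x\bmod1 .
\]
Since $2$ and $3$ are multiplicatively independent, for each $t$ almost every point of the middle third Cantor set is $f_t$-generic. This holds for the natural measure on the set, and for every other ergodic $T_3$-invariant measure of positive entropy. The case $t=0$ with the natural measure is the theorem of Cassels and Schmidt.
\end{exam}

\begin{exam}
Under \eqref{comm}, every periodic orbit of $f^k$ or $g^l$ is the image of a periodic orbit of $e$ with the same Lyapunov exponent. So the set of Lyapunov exponents of periodic orbits of $f$, divided by $\log|\deg f|$, is an invariant of commensurability. For $f_t$ its maximum is $\log(2+t)/\log2$, attained at the fixed point $0$. Hence no two of the maps $f_t$ are commensurable, although they are all topologically conjugate. For $t\ne t'$, the typical points of every ergodic $f_t$-invariant measure of positive entropy are $f_{t'}$-generic. By Corollary~\ref{schw}, the sets of generic points of these maps are pairwise incomparable under inclusion. In contrast, \cite{AKK} gives an uncountable family of piecewise linear maps which all have the same generic points.
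\end{exam}

\begin{exam}
For complex numbers $\alpha,\beta$ of modulus less than $1$, the Blaschke products
\[
f(z)=z\,\frac{z-\alpha}{1-\bar\alpha z},\qquad g(z)=z^2\,\frac{z-\beta}{1-\bar\beta z}
\]
are expanding maps of the unit circle of degrees $2$ and $3$. Both preserve the Lebesgue measure, and in general they do not commute. By Corollary~\ref{rigid}, every common invariant measure is a combination of the Lebesgue measure and a measure of zero entropy. The case $\alpha=\beta=0$ is Rudolph's theorem.
\end{exam}

\begin{exam}
Let $|t|<1/(2\pi)$, $g(x)=3x+t\sin4\pi x$ and $f(x)=3x+2t\sin2\pi x$. Then $f(2x)=2g(x)$, so the maps are commensurable. By Proposition~\ref{equiv}, $x$ is $g$-generic if and only if $2x$ is $f$-generic.
\end{exam}

\appendix
\section{Separation of inverse branches}

We prove Lemma~\ref{sep}, writing $h=h_g$. If $h$ is an analytic diffeomorphism, then
\[
G^{-m}(z+b_m)=h\bigl((h^{-1}(z)+b_m)/q^m\bigr),
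\]
and so $N_b=\cN(h^{-1})$ for all $b$. Conversely, suppose that $N_b$ does not depend on $b$. By \eqref{funct}, $\psi_0$ conjugates both $z\mapsto z+1$ and $G$ to affine maps of $\R$. The first has no fixed point, so it is a translation, and $\psi=\psi_0/\psi_0(1)$ commutes with $z\mapsto z+1$. The second fixes $0$, and $G(1)=q$ gives $\psi\circ G=q\psi$. Hence $h=\psi^{-1}$ and $g$ is linearizable. It remains to show that $N_b$ is independent of $b$ in each of the following two cases.

Suppose first that $\int\log g'\,d\rho$ has the same value $c$ for all invariant $\rho$. By the Liv\v sic theorem \cite{Liv}, $\log g'=c+u\circ g-u$ for a continuous function $u$ on $\T$. Then
\[
\psi_b'(z)=\lim_{m\to\infty}\frac{(G^{-m})'(z+b_m)}{(G^{-m})'(b_m)}=2^{u(0)-u(z)},
\]
which does not depend on $b$.

Suppose next that $N_{b+c}=N_b$ for one $b$ and one $c\ne0$. By the first identity in \eqref{funct} and the density of $\Z$ in $\Z_q$, this equality then holds for every $b$. Thus the set $\Lambda$ of such periods $c$ is a non-zero closed subgroup, hence an ideal, of $\Z_q=\prod_{\ell\mid q}\Z_\ell$, where $\ell$ runs over primes. By the second identity, $qc\in\Lambda$ implies $c\in\Lambda$. So $\Lambda$ is the product of some of the factors $\Z_\ell$. We can therefore write $q=q_1q_2$, with $q_1>1$ coprime to $q_2$, in such a way that $N_b$ depends only on the image of $b$ in $\Z_{q_2}$. If $q_2=1$ we are done. Otherwise, for $b,c\in\Z_{q_2}$ put
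\[
I_c(b;x,x')=\int_{h(x)}^{h(x')}\bigl(N_{b+c}(z)-N_b(z)\bigr)\,dz .
\]
By \eqref{funct}, for $n\in\Z$,
\[
I_c(b;x+n,x'+n)=I_c(b+n;x,x'),\qquad I_{qc}(qb;qx,qx')=I_c(b;x,x').
\]
Let $v\in\Z[1/q_1]$, and choose $m$ with $q^mv\in\Z$. Applying the second relation $m$ times, then the first, and then the second backwards, we obtain
\[
I_c(b;x+v,x'+v)=I_c(b+v;x,x').
\]
The diagonal image of $\Z[1/q_1]$ is dense in $\R\times\Z_{q_2}$. By continuity, $I_c$ is independent of $b$ and invariant under all real translations. Hence $I_c(b;x,x')=C(c)(x'-x)$ for some constant $C(c)$. The function $C$ is a continuous homomorphism from the compact group $\Z_{q_2}$ to $\R$, so it vanishes. Thus $N_{b+c}=N_b$ for all $b$ and $c$. \qed

\end{document}
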